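# Associative submanifolds collapsing onto branched double covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Along a path of coclosed $G_2$–structures, embedded associative submanifolds can collapse onto a branched double cover of another associative submanifold. This article proves that such a degeneration survives every small perturbation of the path, and that every double cover branched along a link occurs. The collapsing submanifolds are built from $\mathbf Z/2\mathbf Z$ harmonic spinors. The residue condition attached to such a spinor singles out the smooth deformations of its graph, and this makes the singular limit tractable.

## 1 Introduction

Let $Y$ be a closed oriented $7$–manifold. Give $\mathbf R\times\mathbf C^3$ the coordinates $(s,z,w,v)$, and set $\omega_z:=\frac i2\,dz\wedge d\bar z$, and likewise for $w$ and $v$.

**Definition 1.1** (cf. [HL82]). A **coclosed $G_2$–structure** on $Y$ is a closed $4$–form $\psi$ which is pointwise linearly equivalent to
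$$\psi^\circ:=\omega_z\wedge\omega_w+\omega_z\wedge\omega_v+\omega_w\wedge\omega_v-ds\wedge\operatorname{Im}(dz\wedge dw\wedge dv).$$
An immersed $3$–manifold $P$ is **associative** if $(i_X\psi)|_P=0$ for every $X\in TY|_P$.

The form $\psi$ determines a metric, and $*\psi$ restricts to the volume form on every associative. The linearisation of the associative equation is a formally self-adjoint operator $D$ of Dirac type on the normal bundle $N$ of $P$ [McL98; AS08]. If $\ker D=0$, then $P$ is **unobstructed**.

**Definition 1.2.** A **branching datum** on $P$ consists of a non-empty link $Z\subset P$ and a Euclidean line bundle $\mathfrak l$ over $P\setminus Z$ with monodromy $-1$ around every meridian. It determines a branched double cover $Q\to P$.

A **$\mathbf Z/2\mathbf Z$ harmonic spinor** is a non-zero $\Phi\in H^1(P\setminus Z,N\otimes\mathfrak l)$ with $D\Phi=0$. It is **non-degenerate** if $|\Phi|\gtrsim\operatorname{dist}(-,Z)^{1/2}$ near $Z$.

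Can embedded associatives converge to a branched cover along a *generic* path of $G_2$–structures? The following shows that they can, with no restriction on the branching datum.

**Theorem 1.3.** *Let $\psi$ be a coclosed $G_2$–structure, let $P\subset Y$ be a closed connected embedded associative, and let $(Z,\mathfrak l)$ be a branching datum on $P$ with cover $Q$. Consider the space of smooth paths $(\psi_t)_{t\in[-1,1]}$ of coclosed $G_2$–structures cohomologous to $\psi$. Every $C^0$ neighbourhood of the constant path contains a non-empty $C^\infty$–open set $\mathscr U$ with the following property.*

*For every path in $\mathscr U$ there are $t_0\in(-1,1)$, a $\psi_{t_0}$–associative $P'$ isotopic to $P$, and a continuous family of embeddings $\jmath_\varepsilon\colon Q\to Y$, $0<\varepsilon\ll1$, such that:*

1. *$\jmath_\varepsilon(Q)$ is $\psi_{t(\varepsilon)}$–associative, where $t(\varepsilon)=t_0+t_2\varepsilon^2+O(\varepsilon^4)$.*
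2. *As $\varepsilon\downarrow0$, $\jmath_\varepsilon$ converges in $C^\infty$ to a double cover of $P'$ branched along a link isotopic to $Z$.*

*Moreover, $t_2\neq0$ on a dense subset of $\mathscr U$.*

The question comes from the proposal to count associative submanifolds [DS11; Joy18; DW19]. Such a count has to account for every degeneration that occurs along generic paths. Joyce [Joy18] discusses intersections, Harvey–Lawson cone singularities and multiple covers, and proposes to count rational homology spheres with weight $\pm|H_1|$. Intersections and cone singularities are studied in [Ber-b], and unbranched covers fall within ordinary bifurcation theory.

Branched covers are harder for two reasons. For fixed $Z$, the operator $D$ on $H^1(N\otimes\mathfrak l)$ has infinite-dimensional cokernel. Also, the graph of $\pm\varepsilon\Phi$ is never $C^1$–close to $P$. To my knowledge, the question has been open.

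If $\psi$ is torsion-free, then the paths in Theorem 1.3 can be taken to be tamed by $*\psi$, because taming is a $C^0$–open condition. They then lie in the class considered in [DS11; Joy18]. If, in addition, $P=S^3$, as in the examples of [Ber-a], and $Z$ is a knot, then $Q$ is a rational homology sphere with $|H_1(Q)|=\det Z$. Rational homology spheres of arbitrarily large weight therefore emerge from $2P$ along generic paths. The theorem does not classify all associatives near $2P$, so it makes no assertion about the invariance of any global count.

The closest earlier result is due to He [He23], who deformed branched double covers of special Lagrangians by means of non-degenerate $\mathbf Z/2\mathbf Z$ harmonic $1$–forms, building on Donaldson [Don21]. The scheme of correcting an approximate solution of high order is taken from there. Bai and Swaminathan [BS21] analysed bifurcations from multiple covers of holomorphic curves. Products with a circle turn these into associatives, but give no control over perturbations that break the symmetry. The deformation theory of the spinors themselves is due to Takahashi [Tak15] and Parker [Par26].

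The main tool is Bera and Walpuski's theory of residue conditions [BW25], recalled in Section 2. A non-degenerate $\Phi$ selects half of the possible $z^{-1/2}$ singularities along $Z$, and admitting these makes $D$ self-adjoint and Fredholm.

Section 3 shows that the graph of $\pm\Phi$ is a smooth copy of $Q$, and that the admitted singularities disappear when they are regarded as normal fields along it. The linearised equation on $Q$ is not elliptic, but the residue condition solves it in $C^\infty$. The change of viewpoint resembles the partial hodograph transform for the thin obstacle problem [KPS15].

Section 4 deforms the graph into associatives (Theorem 4.1), using an estimate that is uniform as ellipticity is lost. Section 5 shows that the hypothesis of Theorem 4.1 is open and can be arranged for every branching datum.

**Conventions.** Constants implicit in $\lesssim$ and $O(-)$ do not depend on $\varepsilon$. A section is **flat** if it vanishes along $Z$ to infinite order, together with all its derivatives. The symbols $\partial,\bar\partial$ denote the complex derivatives in $w$, and $\nabla_w$ denotes the real gradient in $w$.

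## 2 The residue condition of a harmonic spinor

Let $(\psi_t)$ be a smooth family of coclosed $G_2$–structures, defined for $t$ near $0$. Let $P$ be a closed connected embedded submanifold which is associative for every $\psi_t$. If $P$ is an unobstructed $\psi_0$–associative, this can always be arranged by the implicit function theorem and an isotopy of $Y$.

### 2.1 The scaling limit

Identify a neighbourhood of $P$ with a neighbourhood of the zero section of $N$, using the metric of $\psi_0$. Denote fibrewise multiplication by $\varepsilon$ by $\delta_\varepsilon$. In coordinates that are linear on the fibres, the **vertical degree** of a monomial form is the number of its fibre differentials.

The form $\psi_t$ has no terms of vertical degree $0$, and its terms of vertical degree $1$ vanish along $P$. Therefore
$$\Psi_{\varepsilon,t}:=\varepsilon^{-2}\delta_\varepsilon^*\psi_t \tag{2.1}$$
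extends smoothly across $\varepsilon=0$ on bounded subsets of $N$. It is closed, and $\delta_{-1}^*\Psi_{\varepsilon,t}=\Psi_{-\varepsilon,t}$.

The limit $\Psi_{0,t}$ is **quadratic**, meaning that $\delta_\lambda^*\Psi_{0,t}=\lambda^2\Psi_{0,t}$. It does not depend on the tubular neighbourhood. For local sections $n,m$ of $N$,
$$n^*(i_m\Psi_{0,t})=\langle D_tn,m\rangle\operatorname{vol}_P, \tag{2.2}$$
where $(D_t)$ is a smooth family of first order operators with $D_0=D$. Set $\dot D:=\partial_tD_t|_{t=0}$.

### 2.2 Residues

Let $(Z,\mathfrak l)$ be a branching datum.

**Definition 2.3.** Coordinates $(s,z,w,v)$ near a component of $Z$, with $s$ periodic, are **adapted** if:

1. $(s,z)$ are coordinates on $P$ with $Z=\{z=0\}$, and $(w,v)$ are linear on the fibres of $N$;
2. $\psi_0=\sigma(s)^4\psi^\circ$ at the points of $Z$, for a positive function $\sigma$;
3. $z^{1/2}$ is a section of $\mathfrak l\otimes\mathbf C$.

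Adapted coordinates exist. Indeed, $G_2$ acts simply transitively on orthonormal triples whose third vector is normal to the associative plane containing the first two. Moreover, twisting the framing of $Z$ once changes the longitudinal monodromy of $\mathfrak l$.

Write $z=re^{i\vartheta}$ and $j(w,v):=(\bar v,-\bar w)$. By (2.2),
$$\sigma D=2j\,\partial_{\bar z}+B,$$
where $B$ is a combination of $1,r\partial_r,\partial_\vartheta,\partial_s$ with coefficients smooth in $(r,\vartheta,s)$.

Denote by $\mathscr A^\mu$ the space of smooth sections of $N\otimes\mathfrak l$ over $P\setminus Z$ which are $O(r^\mu)$, together with all their derivatives by $r\partial_r,\partial_\vartheta,\partial_s$.

Every symmetric endomorphism of $N$ is the sum of a scalar and the Clifford contraction of a $1$–form with values in the skew endomorphisms commuting with Clifford multiplication. Hence $D$ comes from a Dirac bundle with skew torsion in the sense of [BW25], and the following applies.

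**Theorem 2.4** ([BW25, §§2.1, 2.3, 3.6, 4.2–4.4, 4.6]). *Every section $n$ of $N\otimes\mathfrak l$ with $n,Dn\in L^2$ has a residue $\operatorname{res}n\in H^{-1/2}(Z,\mathbf C^2)$, linear in $n$, such that the following hold:*

1. *If $n=c(s)z^{-1/2}$ near $Z$ with $c$ smooth, then $\operatorname{res}n=c$. The kernel of $\operatorname{res}$ is $H^1$, which is the closure of the compactly supported sections in the graph norm.*
2. *Let $V\subset Z\times\mathbf C^2$ be a complex line subbundle. The restriction $D_V$ of $D$ to the sections with residue in $V$ is self-adjoint and Fredholm.*
3. *If $n\in\operatorname{dom}D_V$ and $Dn\in\mathscr A^0$, then $n\in\mathscr A^{-1}$.*

**Proposition 2.5.** *If $n\in\operatorname{dom}D_V$ and $Dn\in\mathscr A^0$, then $n\in c\,z^{-1/2}+\mathscr A^0$ near $Z$, with $c$ a smooth section of $V$. If $n\in H^1$ and $Dn\in\mathscr A^0$, then $n\in b\,z^{1/2}+\mathscr A^1$, with $b\in C^\infty(Z,\mathbf C^2)$.*

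Both expansions come from one elementary step.

**Lemma 2.6.** *Let $\mu\in\mathbf Z$. If $n,Dn\in\mathscr A^\mu$, then $n\in c(s)z^{\mu+1/2}+\mathscr A^{\mu+1}$ with $c$ smooth.*

*Proof.* The form of $D$ gives $\partial_{\bar z}n\in\mathscr A^\mu$. Expand $n=\sum n_k(r,s)e^{ik\vartheta}$ with $k\in\mathbf Z+\frac12$. Then $(r\partial_r-k)n_k=O(r^{\mu+1})$, with rapid decay in $k$, and the same holds for all derivatives by $r\partial_r$ and $\partial_s$.

Integrate this equation from $0$ if $k<\mu+1$, and from a fixed positive radius otherwise. Since $|k-\mu-1|\geq\frac12$, the resulting terms sum to an element of $\mathscr A^{\mu+1}$. What remains are homogeneous solutions $c_k(s)r^k$ with $k<\mu+1$. Since $n\in\mathscr A^\mu$, only $k=\mu+\frac12$ can occur. ∎

*Proof of Proposition 2.5.* Theorem 2.4 (3) and Lemma 2.6 give $n=cz^{-1/2}+n'$ near $Z$, with $n'\in\mathscr A^0$ and $Dn'\in L^2$. Since $n'$ is bounded, cutting it off at distance $\delta$ from $Z$ gives a family that is bounded in the graph norm as $\delta\downarrow0$. Hence $n'\in H^1$ and $c=\operatorname{res}n$.

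If $n\in H^1$, then this applies with any $V$ and gives $c=0$. Now apply Lemma 2.6 with $\mu=0$. ∎

### 2.3 Regular crossings

By Proposition 2.5, a $\mathbf Z/2\mathbf Z$ harmonic spinor satisfies $\Phi\in bz^{1/2}+\mathscr A^1$. It is non-degenerate exactly when $b$ has no zeros. In that case $V:=\mathbf Cb$ is the residue condition associated with $\Phi$ in [BW25, §4.6].

**Definition 2.7.** The family $(\psi_t)$ has a **regular crossing** at $t=0$ along $(P,\Phi)$ if:

1. $P$ is unobstructed and $\Phi$ is a non-degenerate $\mathbf Z/2\mathbf Z$ harmonic spinor;
2. $\ker D_V=\mathbf R\Phi$;
3. $\langle\dot D\Phi,\Phi\rangle_{L^2}\neq0$.

Adapted coordinates remain adapted if $(w,v)$ is rotated by a loop in $\mathrm{SU}(2)$, or if $ds,z,w,v$ are rescaled by the same positive function of $s$. For non-degenerate $\Phi$, they are from now on chosen so that
$$\Phi\in(z^{1/2},0)+\mathscr A^1\quad\text{and}\quad V=\mathbf C\oplus0. \tag{2.8}$$

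## 3 The graph, I: the limiting problem

### 3.1 The equation near the branching locus

Work in adapted coordinates. Instead of graphs over $(z,s)$, consider graphs
$$z=\xi(w,s),\qquad v=\eta(w,s).$$
For the constant vector $X$ with $z$–component $a$ and $v$–component $a'$, the restriction of $i_X\Psi_{\varepsilon,t}$ to the graph has the form
$$\sigma^4\operatorname{Re}(a'f-ag)\,ds\wedge\omega_w. \tag{3.1}$$
The associative equation for $\Psi_{\varepsilon,t}$ is $f=g=0$. Here $f$ and $g$ are smooth functions of $s$ and of
$$p:=(\varepsilon,t,w,\xi,\eta,\nabla_w\xi,\nabla_w\eta,\partial_s\xi,\partial_s\eta).$$

**Lemma 3.2.** *Set $h:=|\partial\xi|^2-|\bar\partial\xi|^2+\varepsilon^2$. Then*
$$f=2\bar\partial\xi+ih\,\partial_s\bar\eta+f',\qquad g=2\bar\partial\eta-i\,\partial_s\bar\xi+g',$$
*and the following hold:*

1. *$f'=O(|p|^2)$. Its partial derivatives with respect to $\nabla_w\eta$ and $\partial_s\xi$ are $O(|p|^2)$, and those with respect to $\partial_s\eta$ are $O(|p|^3)$.*
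2. *$g'=O(|p|)$. Its partial derivatives with respect to $\nabla_w\xi$, $\nabla_w\eta$ and $\partial_s\xi$ are $O(|p|)$, and those with respect to $\partial_s\eta$ are $O(|p|^2)$.*
3. *If $\Psi_{\varepsilon,t}$ is replaced by any quadratic $4$–form in (3.1), then $f$ is odd and $g$ is even under the simultaneous change of sign of $(w,\eta,\nabla_w\xi,\partial_s\eta)$. Both are affine in $\partial_s\eta$, with coefficient $O(|\nabla_w\xi|^2)$ in $f$ and $O(|\nabla_w\xi|)$ in $g$.*

*Proof.* Write $\sigma^{-4}\Psi_{\varepsilon,t}=\Psi^\circ_\varepsilon+\Theta$, where
$$\Psi_\varepsilon^\circ=\omega_z\wedge(\omega_w+\omega_v)+\varepsilon^2\omega_w\wedge\omega_v-ds\wedge\operatorname{Im}(dz\wedge dw\wedge dv).$$
The form $\Psi^\circ_\varepsilon$ produces the displayed terms. It also contributes monomials $\nabla_w\xi\cdot\partial_s\xi\cdot\nabla_w\eta$ to $f'$, and monomials $\partial_s\xi\cdot\nabla_w\eta\cdot\nabla_w\eta$ and $\nabla_w\xi\cdot\nabla_w\eta\cdot\partial_s\eta$ to $g'$. These obey (1) and (2).

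The form $\sigma^{-4}\psi_t-\psi^\circ$ vanishes along $Z$ for $t=0$, and its part of vertical degree $1$ vanishes along $P$ for every $t$. By (2.1), a term of $\Theta$ of vertical degree $k$ therefore has coefficient $O(|p|^{\max(1,k-1)})$.

After contraction, such a term retains $4-k$ horizontal differentials in $f$, and $3-k$ in $g$. In each monomial of its pull-back to the graph, exactly one differential receives the $s$–derivative. Thus all but at most one of the horizontal differentials give a factor $\nabla_w\xi$, and all of them do if the monomial contains $\partial_s\eta$. Adding the orders proves (1) and (2).

A quadratic form is invariant under $\delta_{-1}$ and has only terms with $k\leq2$. The same count then proves (3). ∎

In particular, at $p=0$ the part of the linearisation containing $w$–derivatives is $2\bar\partial\oplus2\bar\partial$. For small $p$, the system is therefore elliptic on the slices $s=\text{const}$.

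### 3.2 Smoothness

Let $\Phi$ be non-degenerate.

**Proposition 3.3.** *The closure of the graph of $\pm\Phi$ is parametrised by a smooth immersion $\iota\colon Q\to N$. Near $Z$ it is the graph of smooth functions*
$$\xi_0=w^2+O(|w|^3),\qquad\eta_0=O(|w|^2),$$
*with $\xi_0$ even and $\eta_0$ odd in $w$. If $\Phi$ has no zeros in $P\setminus Z$, then $\iota$ is an embedding.*

Ellipticity on the slices is enough once the derivatives along $Z$ are under control.

**Lemma 3.4.** *Let $U(w,s)$ solve a smooth first order system whose linearisation at $U$ is elliptic on the slices. If $\partial_s^kU\in C^{1,1/2}$ for every $k$, then $U$ is smooth.*

*Proof.* Suppose that every $\partial_s^kU$ is of class $C^{m,1/2}$ in $w$, locally uniformly in $s$, for some $m\geq1$. Regard $\partial_sU$ as given. Schauder theory on the slices shows that $U$ is of class $C^{m+1,1/2}$.

For $k\geq1$, the function $\partial_s^kU$ solves a linear elliptic system on each slice. Its coefficients and right-hand side involve only $\partial_s^jU$ with $j\leq k+1$ and $\nabla_w\partial_s^jU$ with $j<k$. Induction on $k$ shows that $\partial_s^kU$ is of class $C^{m+1,1/2}$. Induction on $m$ finishes the proof. ∎

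*Proof of Proposition 3.3.* Set $y:=z^{1/2}$. By (2.8), the graph is given by $w=y+O(|y|^2)$ and $v=O(|y|^2)$. In the coordinates $(\log|y|,\arg y,s)$, the map $(y,s)\mapsto(w,s)$ differs from the identity by $O(|y|)$, with all derivatives. So does its inverse.

Hence $\xi_0-w^2=O(|w|^3)$ and $\eta_0=O(|w|^2)$, and these bounds persist under differentiation by $\log|w|$, $\arg w$ and $s$. It follows that $\partial_s^k(\xi_0,\eta_0)\in C^{1,1}$ for every $k$.

By (2.2), $f=g=0$ for $w\neq0$, and then also for $w=0$ by continuity. Lemma 3.4 gives smoothness. The parities express the invariance of the graph under $\delta_{-1}$. ∎

From now on, $(w,s)$ serve as coordinates on $Q$ near $Z$. They are $C^1$–compatible with $(y,s)$.

### 3.3 The linearisation

The map $\delta_{-1}$ induces the covering involution of $Q$. Choose an invariant complement $\nu\subset\iota^*TN$ of $TQ$ which is spanned by the $z$– and $v$–directions near $Z$. Choose an invariant metric on $N$ which is Euclidean in the adapted coordinates near $Z$. For a small section $u$ of $\nu$, define a section of $E:=\nu^*\otimes\Lambda^3T^*Q$ by
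$$\mathfrak F(u,t,\varepsilon)(X):=u^*(i_X\exp^*\Psi_{\varepsilon,t}),\qquad X\in\nu. \tag{3.5}$$

For $\varepsilon\neq0$, the equation $\mathfrak F=0$ says that $\delta_\varepsilon\circ\exp\circ\,u$ is $\psi_t$–associative. Near $Z$, write $u=(\alpha,\beta)$. The components of $\mathfrak F$ are then $(f,g)$, evaluated on $(\xi_0+\alpha,\eta_0+\beta)$.

Near the zero section of $\nu$, the closed $4$–form $\exp^*\Psi_{\varepsilon,t}$ has a primitive $\lambda$, and $\mathfrak F$ is the differential of $u\mapsto\int_Qu^*\lambda$. Every linearisation of $\mathfrak F$ in $u$ is therefore formally self-adjoint.

Denote by $L_0$ and $\theta_0$ the derivatives of $\mathfrak F$ in $u$ and $t$ at $(0,0,0)$. Let $\hat\Phi$ be the $\nu$–component of the Euler vector field of $N$. Dilations preserve the limiting equation. Together with (2.2), this gives
$$L_0\hat\Phi=0\quad\text{and}\quad\int_Q\theta_0(\hat\Phi)=2\langle\dot D\Phi,\Phi\rangle_{L^2}. \tag{3.6}$$

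Over $Q\setminus Z$, the bundle $\nu$ is isomorphic to the pull-back of $N$. Its invariant and anti-invariant sections correspond to sections of $N\otimes\mathfrak l$ and of $N$ respectively. By (2.2), $L_0$ corresponds to $D$ on both. In particular, $L_0$ is elliptic away from $Z$. These identifications and their derivatives grow at most polynomially near $Z$, so they preserve flatness.

**Proposition 3.7.** *At a regular crossing, the image of $L_0\colon C^\infty(Q,\nu)\to C^\infty(Q,E)$ consists of all $e$ with $\int_Qe(\hat\Phi)=0$.*

The residue condition enters through the next lemma, which needs only the non-degeneracy of $\Phi$.

**Lemma 3.8.** *If $n\in\operatorname{dom}D_V$ and $Dn$ is smooth and flat, then the corresponding section $u$ of $\nu$ extends smoothly over $Q$.*

*Proof.* Modulo $TQ$, the vertical vector $n=(n_w,n_v)$ equals the vector with components
$$\alpha=-\nabla_w\xi_0\cdot n_w,\qquad\beta=n_v-\nabla_w\eta_0\cdot n_w.$$
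Since $V=\mathbf C\oplus0$, Proposition 2.5 gives $n_w=O(|w|^{-1})$ and $n_v=O(1)$. Both gradients are $O(|w|)$. Thus $u$ is bounded, and so is every $\partial_s^ku$, for the same reason.

The derivative of a cut-off at distance $\delta$ from $Z$ has $L^1$ norm $O(\delta)$. Hence no distributions supported on $Z$ appear in $\partial_s^ku$ or in $L_0u$. In particular, $L_0u$ is smooth on $Q$.

Near $Z$, the bounds on $\partial_s^ku$ confine the wave front set of $u$ to covectors annihilating $\partial_s$. At these covectors $L_0$ is elliptic. Therefore $u$ is smooth. ∎

*Proof of Proposition 3.7.* The condition is necessary by (3.6) and self-adjointness. Suppose that $e$ satisfies it.

By Lemma 3.2, $L_0$ is the sum of $2\bar\partial\oplus2\bar\partial$ and an operator that does not lower the order of vanishing in $w$. Now $\bar\partial$ maps the homogeneous polynomials of degree $m+1$ in $w,\bar w$ onto those of degree $m$. So $L_0u=e$ can be solved in formal power series along $Z$. By Borel's lemma, it suffices to treat flat $e$.

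A flat $e$ corresponds to flat sections $m_+$ of $N$ and $m_-$ of $N\otimes\mathfrak l$, with $m_-\perp\Phi$. Since $P$ is unobstructed, $Dn_+=m_+$ has a smooth solution on $P$, and this defines a smooth section of $\nu$. By Theorem 2.4 (2) and Definition 2.7 (2), $D_Vn_-=m_-$ has a solution. By Lemma 3.8, it too defines a smooth section of $\nu$. ∎

Fix an invariant functional $\ell$ with $\ell(\hat\Phi)=1$, given by pairing with a smooth section of $E$ supported away from $Z$.

**Corollary 3.9.** *At a regular crossing, the operator*
$$\mathbf L_0(u,\tau):=(L_0u+\tau\theta_0,\ \ell(u)),\qquad\tau\in\mathbf R,$$
*is bijective on smooth sections and injective on distributional sections.*

*Proof.* Surjectivity follows from Proposition 3.7 and (3.6). If $\mathbf L_0(u,\tau)=0$, then pairing with $\hat\Phi$ gives $\tau=0$. Hence $u$ annihilates $L_0(C^\infty)$, and Proposition 3.7 gives $u\in\mathbf R\hat\Phi$. Finally, $\ell(u)=0$ gives $u=0$. ∎

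## 4 The graph, II: deformation to associatives

This section assumes a regular crossing at $t=0$ and proves the following.

**Theorem 4.1.** *There are continuous families of smooth immersions $\iota_\varepsilon\colon Q\to N$ and of parameters $t(\varepsilon)=t_2\varepsilon^2+O(\varepsilon^4)$, $0<\varepsilon\ll1$, such that $\delta_\varepsilon\circ\iota_\varepsilon$ is $\psi_{t(\varepsilon)}$–associative. As $\varepsilon\downarrow0$, $\iota_\varepsilon$ converges in $C^\infty$ to the graph $\iota$ of $\pm\Phi$. If $\Phi$ has no zeros in $P\setminus Z$, then these associatives are embedded.*

### 4.1 The formal solution

**Proposition 4.2.** *There is a family $(u_\varepsilon,\hat t_\varepsilon)$, smooth in $\varepsilon$ and zero for $\varepsilon=0$, such that $\mathfrak F(u_\varepsilon,\hat t_\varepsilon,\varepsilon)=O(\varepsilon^\infty)$ in every $C^k$ norm. The Taylor series of $\hat t_\varepsilon$ is even.*

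*Proof.* Insert $u=\sum_{k\geq1}\varepsilon^ku^{(k)}$ and $t=\sum_{k\geq1}\varepsilon^kt_k$ into $(\mathfrak F,\ell(u))=0$. The coefficient of $\varepsilon^k$ prescribes $\mathbf L_0(u^{(k)},t_k)$ as a smooth expression in the earlier coefficients. By Corollary 3.9, there is a unique formal solution.

The involution, combined with $\varepsilon\mapsto-\varepsilon$, preserves the equations. By uniqueness, $t_k=0$ for odd $k$. Borel's lemma provides the family. ∎

Denote by $L_\varepsilon$, $\theta_\varepsilon$ and $\mathbf L_\varepsilon$ the analogues of $L_0$, $\theta_0$ and $\mathbf L_0$ at $(u_\varepsilon,\hat t_\varepsilon,\varepsilon)$. Their coefficients are smooth in $\varepsilon$, including at $0$.

### 4.2 The uniform estimate

Set $\rho:=(|w|^2+\varepsilon^2)^{1/2}$ and $T_\delta:=\{|w|<\delta\}\subset Q$. The radius $\delta$ is fixed in Lemma 4.4. For $u=(\alpha,\beta)$, and for a section $e$ of $E$ with components $(e_f,e_g)$ as in (3.1), define
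$$\begin{aligned}
\|u\|_\varepsilon&:=\|u\|_{H^1(Q\setminus T_{\delta/2})}+\big\|(u,\ \nabla_wu,\ \rho^{-1}\bar\partial\alpha,\ \partial_s\alpha,\ \rho\,\partial_s\beta)\big\|_{L^2(T_\delta)},\\
\|e\|'_\varepsilon&:=\|e\|_{L^2(Q)}+\|\rho^{-1}e_f\|_{L^2(T_\delta)}.
\end{aligned}$$
For $\varepsilon=0$, only invariant sections are admitted in this subsection. Then $\alpha$ is even, $\beta$ and $e_f$ are odd, and both norms are finite on smooth sections.

**Proposition 4.3.** *For $0\leq\varepsilon\ll1$, smooth $u$ and $\tau\in\mathbf R$,*
$$\|u\|_\varepsilon+|\tau|\lesssim\|L_\varepsilon u+\tau\theta_\varepsilon\|'_\varepsilon+|\ell(u)|.$$

The essential point is to exclude concentration along $Z$.

**Lemma 4.4.** *There is a $\delta>0$ such that $\|u\|_\varepsilon\lesssim\|L_\varepsilon u\|'_\varepsilon$ for $0\leq\varepsilon\leq\delta$ and every smooth $u$ supported in $T_\delta$.*

*Proof.* Along the family of Proposition 4.2, $p$ is a smooth function of $(w,s,\varepsilon)$ which vanishes for $w=0$, $\varepsilon=0$. So $p=O(\rho)$. Since $f=O(\varepsilon^\infty)$, Lemma 3.2 gives $\bar\partial\xi=O(\rho^2)$. Also $\partial\xi=2w+O(\varepsilon+|w|^2)$. Therefore $\rho^2\lesssim h\lesssim\rho^2$ for small $\rho$.

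Set
$$F:=2\bar\partial\alpha+ih\,\partial_s\bar\beta\quad\text{and}\quad G:=2\bar\partial\beta-i\,\partial_s\bar\alpha.$$
Then
$$\frac{|F|^2}h+|G|^2=\frac{4|\bar\partial\alpha|^2}h+h|\partial_s\beta|^2+4|\bar\partial\beta|^2+|\partial_s\alpha|^2+4\operatorname{Im}\big(\bar\partial\alpha\,\partial_s\beta-\bar\partial\beta\,\partial_s\alpha\big).$$
The last term integrates to zero against $ds\wedge\omega_w$. Thus, in $L^2$ norms and with constants independent of $\delta$,
$$\mathscr E:=\|\rho^{-1}\bar\partial\alpha\|+\|\partial_s\alpha\|+\|\bar\partial\beta\|+\|\rho\,\partial_s\beta\|\lesssim\|\rho^{-1}F\|+\|G\|.$$

For compactly supported functions, $\nabla_w$ and $2\bar\partial$ have the same $L^2$ norm. This and the Poincaré inequality on the slices give
$$\|\nabla_w\alpha\|\lesssim\delta\mathscr E,\qquad\|\nabla_w\beta\|\lesssim\mathscr E,\qquad\|u\|\lesssim\delta\mathscr E.$$

By Lemma 3.2, the components of $e:=L_\varepsilon u$ satisfy
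$$\rho^{-1}|e_f-F|+|e_g-G|\lesssim|u|+|\nabla_w\alpha|+\rho\big(|\nabla_w\beta|+|\partial_s\alpha|+\rho|\partial_s\beta|\big).$$
The right-hand side has $L^2$ norm $\lesssim\delta\mathscr E$. For small $\delta$ it can be absorbed, which leaves $\mathscr E\lesssim\|e\|'_\varepsilon$. Once $\delta$ is fixed, $\|u\|_\varepsilon\lesssim\mathscr E$. ∎

*Proof of Proposition 4.3.* Set $K:=Q\setminus T_{\delta/4}$. For small $\varepsilon$, the operators $L_\varepsilon$ are uniformly elliptic on $K$. By Lemma 3.2 (1), $\partial_tf=O(\rho)$, so $\|\theta_\varepsilon\|'_\varepsilon\lesssim1$. Apply Lemma 4.4 to a cut-off of $u$, and the interior elliptic estimate on $K$. This yields
$$\|u\|_\varepsilon\lesssim\|L_\varepsilon u+\tau\theta_\varepsilon\|'_\varepsilon+\|u\|_{L^2(K)}+|\tau|. \tag{4.5}$$

If the assertion fails, there are $\varepsilon_n\to0$, possibly equal to $0$, and $(u_n,\tau_n)$ with $\|u_n\|_{\varepsilon_n}+|\tau_n|=1$ for which its right-hand side tends to $0$. Along a subsequence, $\tau_n\to\tau$, and $u_n\to u$ weakly in $L^2(Q)$ and strongly in $L^2(K)$.

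The coefficients converge smoothly, so $\mathbf L_0(u,\tau)=0$ in the sense of distributions on $Q$. By Corollary 3.9, $(u,\tau)=0$. This contradicts (4.5). ∎

### 4.3 Correction of the formal solution

*Proof of Theorem 4.1.* Let $\varepsilon>0$. Since $\rho\geq\varepsilon$, Proposition 4.3 implies
$$\|u\|_{H^1}+|\tau|\lesssim\varepsilon^{-2}\|\mathbf L_\varepsilon(u,\tau)\|_{L^2\oplus\mathbf R}.$$
Such an estimate forces $L_\varepsilon$ to be elliptic. Being formally self-adjoint, it has index zero. Hence $\mathbf L_\varepsilon$ has index zero and is invertible.

Applying the estimate to derivatives of $u$ gives
$$\|u\|_{H^{k+1}}\lesssim_k\varepsilon^{-2}\big(\|L_\varepsilon u\|_{H^k}+\|u\|_{H^k}\big).$$
By induction, $\mathbf L_\varepsilon^{-1}\colon H^k\oplus\mathbf R\to H^{k+1}\oplus\mathbf R$ has norm $O(\varepsilon^{-2k-2})$.

For $k\geq2$, consider the map
$$H^{k+1}\oplus\mathbf R\to H^k\oplus\mathbf R,\qquad(u,\tau)\mapsto\big(\mathfrak F(u_\varepsilon+u,\hat t_\varepsilon+\tau,\varepsilon),\ \ell(u)\big).$$
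Its second derivative is uniformly bounded on a fixed small ball, and its value at $0$ is $O(\varepsilon^\infty)$. For small $\varepsilon$, the contraction principle gives a unique zero $(u,\tau)$ in the ball of radius $\varepsilon^{2k+3}$. This zero has size $O(\varepsilon^\infty)$ and depends continuously on $\varepsilon$.

The zeros for different $k$ agree for small $\varepsilon$ by uniqueness, and they are smooth by elliptic regularity. Set $\iota_\varepsilon:=\exp\circ(u_\varepsilon+u)$ and $t(\varepsilon):=\hat t_\varepsilon+\tau$. The last assertion holds because embeddings form a $C^1$–open set. ∎

## 5 Regular crossings: stability and existence

### 5.1 Stability

The next result is a version of Parker's deformation theorem [Par26], which is proved there by the Nash–Moser method. A direct proof is included because, on the graph, the ordinary implicit function theorem suffices.

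**Proposition 5.1.** *Suppose that $(\psi_t)$ has a regular crossing at $0$. Every sufficiently $C^\infty$–close family has a regular crossing at some $t_0$ near $0$, whose associative, branching locus and graph are $C^1$–close to the given ones.*

Denote by $X_0$ and $Y_0$ the completions of the smooth invariant sections of $\nu$ and $E$ in the norms $\|-\|_0$ and $\|-\|_0'$. By Proposition 4.3 and Corollary 3.9, $\mathbf L_0\colon X_0\oplus\mathbf R\to Y_0\oplus\mathbf R$ is an isomorphism.

Let $S:=\chi(|w|)\partial_s$, where $\chi$ is supported in $[0,\delta)$ and equals $1$ near $0$. The flow of $S$, acting componentwise, defines strongly continuous groups on $X_0$ and $Y_0$. Denote their generators by $S$ as well, and set
$$\mathscr X:=\{u\in H^8:S^ju\in X_0\text{ for }0\leq j\leq8\},\qquad\mathscr Y:=\{e\in H^7:S^je\in Y_0\text{ for }0\leq j\leq8\}.$$

**Lemma 5.2.**

1. *For every quadratic $4$–form, formula (3.5) defines a smooth map from a neighbourhood of $0\in\mathscr X$ to $\mathscr Y$. This map and its derivatives depend continuously on the form, and smoothly on parameters.*
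2. *$\mathbf L_0\colon\mathscr X\oplus\mathbf R\to\mathscr Y\oplus\mathbf R$ is an isomorphism.*

*Proof.* On $T_\delta$, consider the weighted jet
$$Ju:=\big(\alpha,\ \partial_s\alpha,\ \nabla_w\beta,\ |w|^{-1}\beta,\ |w|^{-1}\nabla_w\alpha,\ |w|\,\partial_s\beta\big).$$
Its $L^2$ norm is controlled by $\|u\|_0$. For $|w|^{-1}\beta$, this is Wirtinger's inequality on circles, since $\beta$ is odd. For even compactly supported $\alpha$,
$$\||w|^{-1}\partial\alpha\|_{L^2}\leq3\,\||w|^{-1}\bar\partial\alpha\|_{L^2}.$$
Indeed, the two norms agree on the angular mode $k=0$. On the other even modes, the Mellin multipliers of the two operators have ratio $|i\kappa+1+k|/|i\kappa+1-k|\leq3$, $\kappa\in\mathbf R$.

By Lemma 3.2 (3), $(|w|^{-1}f,g)$ is a smooth function of $(|w|,\arg w,s)$ and $Ju$.

Let $\mathscr B$ be the space of functions $a$ on $T_\delta$ with $S^ja\in L^2$ for $j\leq8$ and $S^ja\in L^\infty$ for $j\leq4$. In a product with at most eight derivatives, at most one factor carries more than four. Hence $\mathscr B$ is a Banach algebra on which composition with smooth functions is smooth.

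The map $J\colon\mathscr X\to\mathscr B$ is bounded. The $L^\infty$ bounds follow from $H^4\subset C^2$ and the vanishing of $\beta$ and $\nabla_w\alpha$ along $Z$. Since $\mathfrak F$ is also smooth from $H^8$ to $H^7$, this proves (1).

The same description shows that the conjugates of $\mathbf L_0$ by the flow of $S$ form a smooth family of isomorphisms $X_0\oplus\mathbf R\to Y_0\oplus\mathbf R$. Therefore, if $\mathbf L_0(u,\tau)\in\mathscr Y\oplus\mathbf R$, then $S^ju\in X_0$ for $j\leq8$.

In particular, $\partial_s^8u\in L^2$ near $Z$, and $L_0u\in H^7$. At every non-zero covector near $Z$, one of $\partial_s^8$ and $L_0$ is elliptic. Elsewhere $L_0$ is elliptic. Hence $u\in H^8$, which proves (2). ∎

*Proof of Proposition 5.1.* Let $(\psi'_t)$ be close to $(\psi_t)$. Since $P$ is unobstructed, it deforms to $\psi_t'$–associatives for $t$ in a fixed interval about $0$. Translate these back to $P$ along the fibres of $N$. The resulting quadratic forms $\Psi'_{0,t}$ are $C^\infty$–close to $\Psi_{0,t}$. By Lemma 5.2, there is a unique small $(u,t_0)\in\mathscr X\oplus\mathbf R$ with $\ell(u)=0$ which solves the equation for $\Psi'_{0,t_0}$.

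The translates of $u$ by the flow of $S$ depend continuously on the time, and they solve a smooth family of equations of the same kind. By the uniqueness in the implicit function theorem, they depend smoothly on the time. Thus $S^ju\in\mathscr X$ for every $j$. By Lemma 3.4 and ellipticity away from $Z$, $u$ is smooth.

The new function $\xi$ is even and $C^2$–close to $\xi_0$. So $|\xi(w,s)-\xi(0,s)|$ and the Jacobian of $w\mapsto\xi$ are both comparable to $|w|^2$. The projection to $P$ has degree two, is invariant under the involution, and is an orientation-preserving local diffeomorphism off $\{w=0\}$. It is therefore a double cover branched along the link $\{z=\xi(0,s)\}$.

Hence the new submanifold is the graph of $\pm\Phi'$ for a harmonic $\Phi'$. Near the link, $|\Phi'|$ is comparable to $|w|$ and $|\nabla\Phi'|\lesssim|w|^{-1}$. Thus $\Phi'$ is a non-degenerate $\mathbf Z/2\mathbf Z$ harmonic spinor.

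Unobstructedness is an open condition, and condition (3) of Definition 2.7 persists by (3.6). The new operator $\mathbf L_0'$ is invertible on $\mathscr X\oplus\mathbf R$, so the smooth invariant kernel of $L_0'$ has dimension at most one. By Lemma 3.8, $\ker D'_{V'}$ injects into this kernel. Therefore $\ker D'_{V'}=\mathbf R\Phi'$. ∎

### 5.2 Existence

Examples are obtained by choosing the spinor first and adjusting the operator to it. For related constructions which vary the background geometry, see [HP24; CH26].

**Proposition 5.3.** *Let $P$ be a closed connected associative with a branching datum $(Z,\mathfrak l)$. There is a smooth symmetric endomorphism $A$ of $N$ such that:*

1. *$D+A$ has a non-degenerate $\mathbf Z/2\mathbf Z$ harmonic spinor $\Phi$ with this branching datum and without zeros in $P\setminus Z$;*
2. *$D+A$ is invertible on sections of $N$, and $\ker(D+A)_V=\mathbf R\Phi$.*

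*Proof.* Choose adapted coordinates and set $\varepsilon=t=0$. For $(\xi,\eta)=(w^2,0)$, Lemma 3.2 and parity give $f=O(|w|^3)$ and $g=O(|w|^2)$.

Adding a term $(\alpha,\beta)$ which is homogeneous of degree $m+1\geq3$ in $w,\bar w$ changes $(f,g)$ by $(2\bar\partial\alpha,2\bar\partial\beta)+O(|w|^{m+1})$. Induction and Borel's lemma therefore give an even $\xi=w^2+O(|w|^4)$ and an odd $\eta=O(|w|^3)$ for which $f$ and $g$ are flat.

Their graph is that of $\pm\Phi$, where $\Phi$ is a section of $N\otimes\mathfrak l$ near $Z$, $|\Phi|$ is comparable to $r^{1/2}$, and $D\Phi$ is flat. Since $\operatorname{rk}N>\dim P$, $\Phi$ extends over $P\setminus Z$ without zeros. Set $e:=D\Phi$ and
$$A_0:=-\frac{e\otimes\Phi+\Phi\otimes e}{|\Phi|^2}+\frac{\langle e,\Phi\rangle}{|\Phi|^4}\,\Phi\otimes\Phi.$$
This is a single-valued symmetric endomorphism. It is flat, hence smooth on $P$, and $(D+A_0)\Phi=0$.

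It remains to remove the superfluous kernel. Suppose that an element of either kernel in (2) is pointwise a real multiple $a\Phi$ of $\Phi$. Then the Clifford product of $da$ and $\Phi$ vanishes, so $da=0$. In the twisted case $a$ is a constant. In the untwisted case $a$ is a parallel section of $\mathfrak l$, hence zero.

Let $\Pi$ be the pointwise projection onto $\Phi^\perp$. Both kernels are finite-dimensional. So there is a $\chi\in C_c^\infty(P\setminus Z,[0,1])$ for which $\langle\chi\Pi-,-\rangle_{L^2}$ is positive definite on $\ker(D+A_0)$, and on the $L^2$ orthogonal complement of $\Phi$ in $\ker(D+A_0)_V$. Since $\Pi\Phi=0$, first order perturbation theory shows that $A:=A_0+\lambda\chi\Pi$ has the required properties for small $\lambda>0$. ∎

### 5.3 Assembly

*Proof of Theorem 1.3.* Take $A$ from Proposition 5.3. Let $n$ denote the fibre variable of $N$, and let $\chi$ be a compactly supported cut-off function equal to $1$ near $0$. For small $R>0$ set
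$$\psi_t:=\psi+d\Big(\tfrac12\chi(|n|/R)\,\langle(A+t)n,n\rangle\operatorname{vol}_P\Big),\qquad t\in[-1,1].$$

The added form is exact, vanishes along $P$, and is $O(R)$ in $C^0$. Thus $(\psi_t)$ is a path of coclosed $G_2$–structures in the prescribed neighbourhood, and $P$ is associative for all of them. By (2.2), $D_t=D+A+t$. Hence $\dot D=1$, and the path has a regular crossing at $0$ whose graph is embedded.

By Proposition 5.1, every path in a $C^\infty$ neighbourhood $\mathscr U$ of this one has a regular crossing with embedded graph. Theorem 4.1 supplies the embeddings $\jmath_\varepsilon=\delta_\varepsilon\circ\iota_\varepsilon$. They converge to the composition of $\iota$ with the bundle projection, which is the branched cover. Undoing the isotopy of Section 2 proves (1) and (2).

Finally, take a path in $\mathscr U$, normalised near its crossing as in Section 2. Add to it an exact form which equals $\lambda\,d(|n|^4\operatorname{vol}_P)$ near $P$. This leaves the crossing unchanged and adds $\lambda\varepsilon^2d(|n|^4\operatorname{vol}_P)$ to $\Psi_{\varepsilon,t}$.

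The first order coefficients in Proposition 4.2 do not change. Pairing the second order equation with $\hat\Phi$ and using (3.6) shows that $t_2$ changes by
$$-\frac{4\lambda\int_P|\Phi|^4}{\langle\dot D\Phi,\Phi\rangle_{L^2}}.$$
So $t_2\neq0$ for all but one value of $\lambda$, which proves the density. ∎
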